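\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corone}{Corollary 1}
\newtheorem*{cortwo}{Corollary 2}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\tr{\operatorname{tr}}
\def\Haar{\mathrm{Haar}}
\def\HS{\mathrm{HS}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\eps{\varepsilon}

\begin{document}

\title{Microstates free entropy and free group subfactors.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a free analog of Sinai's factor theorem. If $x_1,\dots,x_n$, $n\geq 2$, have finite microstates free entropy, then the von Neumann algebra $M$ they generate contains the free group factor $L(\mathbb F_\infty)$. Thus von Neumann's problem has a positive answer for all such factors. The copy of $L(\mathbb F_\infty)$ can be chosen free from any given amenable subalgebra of $M$. When $M$ is a free group factor, this proves Popa's weak FC conjecture. We also show that $M$ contains tuples of every length with finite free entropy in the presence of $M$, so that free entropy dimension is unbounded on the generating sets of $M$.
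\end{abstract}

\maketitle

\section{Introduction.}

In \cite{Sh03}, Shlyakhtenko related Voiculescu's microstates free entropy \cite{V2}, \cite{V3} to Gaboriau's cost \cite{Ga}. He attached to a measured equivalence relation $R$ a free dimension $\delta(R)\leq C(R)$, equal to the cost when $R$ is treeable, and he introduced a dynamical version which he computed for free shifts. Both of the classical theories behind this comparison contain a theorem saying that size forces the presence of the model object. By Sinai's theorem \cite{Si}, an ergodic transformation of positive entropy has a Bernoulli factor. An ergodic equivalence relation of cost greater than one contains the orbits of a free action of $\mathbb F_2$ (see \cite{KM}, \cite{GL}).

This paper proves such a theorem for free entropy. Below, $\chi(\,\cdot:M)$ is free entropy in the presence of $M$, and $h(Q:M)$ is the $1$-bounded entropy of $Q$ in the presence of $M$ \cite{Ju07}, \cite{Ha}. Both are recalled in Section \ref{sec:prelim}. The number $h(Q:M)$ is finite whenever $Q$ is amenable.

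\begin{thmA}
Let $M$ be a tracial von Neumann algebra with separable predual, containing self-adjoint elements $x_1,x_2$ with $\chi(x_1,x_2:M)>-\infty$. Let $Q\subset M$ be a von Neumann subalgebra with $h(Q:M)<\infty$. Then $M$ contains an infinite free semicircular family which is free from $Q$. In other words,
\[
Q\subset Q*L(\mathbb F_\infty)\subset M.
\]
\end{thmA}

\begin{corone}
If $n\geq2$ and $\chi(x_1,\dots,x_n)>-\infty$, then $W^*(x_1,\dots,x_n)$ contains $L(\mathbb F_\infty)$ as a subfactor.
\end{corone}

Von Neumann's problem for II$_1$ factors asks whether every non-amenable factor contains $L(\mathbb F_2)$. Approximately free elements exist in every II$_1$ factor \cite{Po}, so the difficulty is to obtain exact freeness. This was achieved for wreath products by Gaboriau and Lyons \cite{GL}, and for small analytic perturbations of the semicircular law by Guionnet and Shlyakhtenko \cite{GS}. Corollary 1 assumes no group structure, no regularity of the law, and no closeness to a semicircular law.

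\begin{cortwo}
Let $2\leq n\leq\infty$. For every amenable subalgebra $Q\subset L(\mathbb F_n)$ there is a Haar unitary in $L(\mathbb F_n)$ which is free from $Q$.
\end{cortwo}

This is Popa's weak FC conjecture, where FC stands for ``freely complemented''; see \cite{BP}, \cite{BDH}. Boschert, Davis and Hiatt \cite{BDH} verified it for the known maximal amenable abelian subalgebras. To our knowledge the general case was open.

\begin{thmB}
Let $M$ be as in Theorem A. There are self-adjoint $y_1,y_2,\dots\in M$ with $\chi(y_1,\dots,y_n:M)>-\infty$ for every $n$. If $M$ is finitely generated, the free entropy dimension $\delta_0$ is unbounded on its finite generating sets.
\end{thmB}

The dependence of $\delta_0$ on generators was first shown by the recent isomorphism of the free group factors \cite{OAI}; see also \cite{Sh26}. By Theorem B it occurs in every factor generated by a tuple of finite entropy. We do not use the results of \cite{OAI} or \cite{Sh26}.

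The proof has three parts. We regard the elements of $M$ as functions of a random microstate. In Sections \ref{sec:defect} and \ref{sec:extract} we show that, whatever $O(N^2)$ bits one knows about an $N\times N$ microstate, some element of $M$ is close to a Gaussian matrix independent of those bits. This element is built from long words. Using a long word to convert a small motion of the generators into a large motion is an idea of \cite{OAI}. Our estimates combine it with Popa's free independence theorem \cite{Po}, Ball's Markov type inequality \cite{Ba}, and a martingale embedding in the spirit of \cite{EMZ}.

In Section \ref{sec:sequence} we superpose such elements at finer and finer scales. This gives an infinite sequence in $M$ whose relative entropy with respect to independent Gaussian matrices is finite. In Section \ref{sec:bm} we take this sequence as the coefficients of a path in $M$. The path is a free Brownian motion, lying outside $M$, plus a drift of finite energy. Subtracting the predictable part of the drift leaves an exact free Brownian motion inside $M$. This is the innovation construction of filtering theory. Related arguments appear in \cite{Fo} and, in free probability, in \cite{BCG} and \cite{Da}.

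We do not know whether the hypothesis of Corollary 1 can be weakened to $\delta_0>1$, which would be the closer analog of cost greater than one. Von Neumann's problem for general factors is not settled here.

\section{Preliminaries and Notation.}\label{sec:prelim}

\subsection{Basic notation.}
We write $\tr$ for the normalized trace on the algebra $M_N$ of $N\times N$ matrices, and $|A|=\tr(A^*A)^{1/2}$. For a tuple, $|A|^2=\sum|A_i|^2$. If $A$ is random, $\|A\|_2=(\E|A|^2)^{1/2}$. The operator norm is $\|\cdot\|$. Constants independent of $N$ are denoted by $\kappa$.

A \emph{GUE matrix} $G$ is a centered isotropic Gaussian vector in the space $M_N^{sa}$ of self-adjoint matrices, with $\|G\|_2=1$. Its law is $\gamma$. A \emph{Ginibre matrix} $C$ is a centered isotropic Gaussian vector in the real Hilbert space $M_N$, with $\|C\|_2=1$. Then $(C+C^*)/\sqrt2$ is a GUE matrix.

A \emph{Hermitian Brownian motion} $H_s$ is normalized so that $H_1$ is a GUE matrix. Thus $dH\,A\,dH=\tr(A)\,ds$. The \emph{unitary Brownian motion} driven by $H$ is the solution of $dW=i\,dH\,W-\frac12W\,ds$, $W_0=1$. By It\^o's isometry,
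\begin{equation}\label{eq:ubm}
\|W_s-1\|_2^2\leq s,\qquad \|W_s-1-iH_s\|_2\leq 2s.
\end{equation}

\subsection{Relative entropy.}
Let $A$ be a random tuple of $N\times N$ matrices and $\F$ a $\sigma$-algebra. We write $D(A\,\|\,\nu\mid\F)$ for $N^{-2}$ times the expected relative entropy, with respect to $\nu$, of the conditional law of $A$ given $\F$. We omit $\F$ if it is trivial. Mutual information is also normalized by $N^{-2}$. Besides the chain rule and the data processing inequality, we use three facts.

\begin{enumerate}
\item[(E1)] (Talagrand \cite{Ta}.) If $A$ is self-adjoint, there is a GUE matrix $G$ independent of $\F$ with $\|A-G\|_2^2\leq2D(A\,\|\,\gamma\mid\F)$. One can take $G$ measurable with respect to $A$, $\F$ and one auxiliary independent random variable.
\item[(E2)] For every Borel set $S$, we have $\mathbb P(A\in S)\log(1/\nu(S))\leq N^2D(A\,\|\,\nu)+\log2$.
\item[(E3)] Let $A,A'$ be self-adjoint $k$-tuples, and let $G$ be a $k$-tuple of independent GUE matrices, independent of $(A,A')$. For $t>0$,
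\begin{multline*}
\big|D(A+\sqrt tG\,\|\,\gamma^k)-D(A'+\sqrt tG\,\|\,\gamma^k)\big|\\
\leq\big(\sqrt{k/t}+\|A\|_2+\|A'\|_2\big)\|A-A'\|_2.
\end{multline*}
\end{enumerate}
Inequality (E3) is of the type proved in \cite{PW}. To obtain it, differentiate the entropy along the segment from $A$ to $A'$. The gradient of the log-density of a noisy variable $Y=A''+\sqrt tG$ is $-N^2t^{-1/2}\,\E(G\mid Y)$, which has norm at most $N^2\sqrt{k/t}$.

\subsection{Entropy in the presence of an algebra.}
We refer to \cite{V2}, \cite{V3} for microstates, which we always take with a bound on the operator norm. For a self-adjoint $n$-tuple $x$ in $M$, let $\chi(x:M)$ be the infimum of $\chi(x:x')$ over finite self-adjoint tuples $x'$ in $M$.

The Gaussian density is essentially constant on a set of microstates. Hence $\chi(x:M)>-\infty$ if and only if there is a $\kappa$ with the following property. For every $x'$ and every precision, and for infinitely many $N$, the set of microstates for $x$ which extend to microstates for $(x,x')$ has $\gamma^n$-measure at least $e^{-\kappa N^2}$. It is enough to take $x'$ from a generating sequence of $M$.

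The condition $h(Q:M)<\infty$ means that there is a $\kappa$ with the following property \cite{Ha}. For every finite tuple $q$ in $Q$ and every $\eps>0$, there are a finite tuple $x'$ in $M$ and a precision such that, for large $N$, the microstates for $q$ in the presence of $x'$ are covered by $e^{\kappa N^2}$ neighborhoods of radius $\eps$ of unitary orbits. If $Q$ is amenable, it is hyperfinite \cite{Co}, and one orbit suffices.

\subsection{Models.}
We work with a sequence of sizes $N\to\infty$ such that each positive integer divides all but finitely many of them. Limits in $N$ are taken along a fixed free ultrafilter.

\begin{defn}
A \emph{model} of $(M,\tau)$ is a trace-preserving embedding $x\mapsto(x^N)$ of $M$ into the tracial ultraproduct of algebras $L^\infty(\Omega_N)\otimes M_N$, where the $\Omega_N$ are probability spaces, such that $\tr x^N\to\tau(x)$ in probability for all $x\in M$.
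\end{defn}

Any sequence of random matrices whose $\|\cdot\|_2$-distance from $x^N$ tends to zero is also called a representative of $x$. Unless we say otherwise, representatives are bounded by $\|x\|$, and are self-adjoint or unitary if $x$ is. We enlarge $\Omega_N$ whenever more randomness is needed. If $\Theta^N$ are arbitrary random unitaries, then $x\mapsto(\Theta^Nx^N\Theta^{N*})$ is again a model, which we call \emph{conjugate} to the first. A self-adjoint $n$-tuple $x$ has \emph{finite entropy in the model} if it has representatives with $\lim D(x^N\,\|\,\gamma^n)<\infty$.

\begin{lem}\label{lem:model}
Under the hypotheses of Theorem A, there is a model of $M$ in which $(x_1,x_2)$ has finite entropy, and which is conjugate to a model in which all elements of $Q$ have non-random representatives.
\end{lem}

\begin{proof}
Extend $x_1,x_2$ to a generating sequence of $M$ which includes a generating sequence of $Q$. For each $j$, choose a large $N$ for which the pairs extending to microstates for $(x_1,\dots,x_j)$ of precision $1/j$ form a set of measure at least $e^{-\kappa N^2}$. Condition $\gamma^2$ on this set and choose the extensions measurably. The density of $(x_1^N,x_2^N)$ with respect to $\gamma^2$ is at most $e^{\kappa N^2}$.

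To get the divisibility condition on the sizes, delete $o(N)$ rows and columns and rescale the pair by a factor $1+o(1)$. The density bound passes to the marginal. Every outcome is still a microstate, with precision tending to zero.

Let $q$ consist of the first $k$ generators of $Q$, and let $\eps=1/k$. If $k\to\infty$ slowly enough, all values of $q^N$ lie in a union of $e^{\kappa'N^2}$ neighborhoods of radius $\eps$ of unitary orbits. Condition on the most likely of these neighborhoods. The density of the pair is then at most $e^{O(N^2)}$, and $q^N$ is conjugate, up to $2\eps$, to a non-random tuple.
\end{proof}

\subsection{Two freeness theorems.}

\begin{enumerate}
\item[(F1)] (Voiculescu \cite{V98}, Biane \cite{Bi}.) Let a GUE matrix, or a unitary Brownian motion, be independent of a family of bounded random matrices whose $*$-moments converge in probability. Then the joint $*$-moments converge in probability. In the limit one obtains a standard semicircular element, respectively a free unitary Brownian motion, which is free from the family.
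\item[(F2)] (Popa \cite{Po}.) Let $M_0\subset\widetilde M$ be II$_1$ factors with separable preduals and $M_0'\cap\widetilde M=\mathbb C$. Then the ultrapower of $M_0$ contains a sequence of Haar unitaries which are free from each other and from $\widetilde M$.
\end{enumerate}

\subsection{A volume lemma.}
The next lemma is proved by the volume argument of \cite{V3}.

\begin{lem}\label{lem:volume}
Suppose that $(x_1,x_2)$ has finite entropy in a model of $M$.
\begin{enumerate}
\item The law of $x_2$ has no atoms.
\item $W^*(x_1,x_2)'\cap M=\mathbb C$.
\item Let $e_1,e_2,e_3$ be the spectral projections of $x_2$ for three consecutive intervals of mass $1/3$. Then $e_ix_1e_1$ has right support $e_1$ for $i=2,3$.
\end{enumerate}
In particular $W^*(x_1,x_2)$ and $M$ are II$_1$ factors.
\end{lem}

\begin{proof}
If one of the assertions fails, there is a projection $q\in M$ of trace $\alpha>0$ satisfying, respectively,
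\[
(x_2-\lambda)q=0;\qquad [q,x_1]=[q,x_2]=0,\ \alpha<1;\qquad q\leq e_1,\ e_ix_1q=0.
\]
In the third case we represent $e_1,e_2,e_3$ by the spectral projections of $x_2^N$ for the three thirds of its eigenvalues, as we may by (1), and we condition on $x_2^N$.

Fix $\eps>0$. With probability tending to one, $(x_1^N,x_2^N)$ is bounded in $|\cdot|$ and satisfies the relevant equation up to $\eps$, for some projection of rank $(\alpha+o(1))N$. For a fixed projection, the equation defines a real affine subspace of codimension $(a+o(1))N^2$. The projection ranges over a Grassmannian of dimension $(b+o(1))N^2$. In the three cases, $(a,b)$ equals
\[
(2\alpha-\alpha^2,\ 2\alpha-2\alpha^2),\quad(4\alpha-4\alpha^2,\ 2\alpha-2\alpha^2),\quad(\tfrac23\alpha,\ \tfrac23\alpha-2\alpha^2).
\]
The Grassmannian has an $\eps$-net in operator norm with at most $\kappa^{N^2}\eps^{-(b+o(1))N^2}$ elements \cite{Sz}. So the pair lies, with probability tending to one, in a set of Gaussian measure at most $\kappa^{N^2}\eps^{(a-b+o(1))N^2}$. Since $a>b$ and $\eps$ is arbitrary, this contradicts (E2).
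\end{proof}

\section{The Defect of a Model.}\label{sec:defect}

A \emph{record} is a sequence of random variables $\xi^N$ such that $\xi^N$ takes at most $e^{\kappa N^2}$ values. No relation between the record and the model is assumed. The unit ball of $M_N$ has an $\eps$-net in operator norm with at most $(3/\eps)^{2N^2}$ elements. Hence any bounded sequence of random matrices is within $\eps$ of a record.

\begin{defn}
The \emph{defect} of a model of $M$ is
\[
\rho=\sup_\xi\ \inf_{z\in M}\ \inf_C\ \lim\|z^N-C^N\|_2,
\]
where $\xi$ ranges over records, and $C^N$ over Ginibre matrices independent of $\xi^N$.
\end{defn}

\begin{lem}\label{lem:tuples}
Let $\xi$ be a record, $k\geq1$ and $\eps>0$. There are $z_1,\dots,z_k\in M$ and Ginibre matrices $C_1,\dots,C_k$ such that $\xi,C_1,\dots,C_k$ are independent and $\lim\|z_i^N-C_i^N\|_2<\rho+\eps$ for all $i$.
\end{lem}

\begin{proof}
Put $\xi_1=\xi$. Given $\xi_i$, choose $z_i$ within $\rho+\eps/3$ of a Ginibre matrix $C_i$ independent of $\xi_i$. Choose a record $\tilde z_i$ within $\eps/3$ of $z_i^N$, and put $\xi_{i+1}=(\xi_i,\tilde z_i)$.

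Now realize $C_i$ as a function of $\xi_{i+1}$ and a new independent variable, without changing the joint law of $(\xi_{i+1},C_i)$. Then $C_i$ is within $\rho+2\eps/3$ of $\tilde z_i$. It is independent of $\xi_i$ together with the earlier auxiliary variables, and hence of $(\xi,C_1,\dots,C_{i-1})$.
\end{proof}

Suppose that $M=M_m\otimes M'$. Matrix units lift to random matrix units, since $m$ divides $N$. So a model of $M$ is conjugate to the tensor product of the identity of $M_m$ with a model of $M'$ of size $N/m$. We call the latter a \emph{corner model}.

\begin{lem}\label{lem:corner}
Conjugate models have the same defect. The defect of a model is at most the defect of any of its corner models.
\end{lem}

\begin{proof}
Let $\Theta$ be the conjugating unitary and $\xi$ a record. Choose a unitary-valued record $\tilde\Theta$ with $\|\Theta-\tilde\Theta\|\leq\eps$. If $C$ is a Ginibre matrix independent of $(\xi,\tilde\Theta)$, then $\tilde\Theta C\tilde\Theta^*$ is a Ginibre matrix independent of $\xi$, and
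\[
\|\Theta z^N\Theta^*-\tilde\Theta C\tilde\Theta^*\|_2\leq\|z^N-C\|_2+2\eps.
\]
This proves the first statement.

For the second, apply Lemma \ref{lem:tuples} to the corner model with $k=m^2$. This gives $z_{pq}\in M'$ and $C_{pq}$ for $1\leq p,q\leq m$. The matrix $m^{-1/2}\sum e_{pq}\otimes C_{pq}$ is a Ginibre matrix independent of $\xi$. Its squared distance from the representative of $m^{-1/2}\sum e_{pq}\otimes z_{pq}$ is the average of the numbers $\|z_{pq}^N-C_{pq}\|_2^2$.
\end{proof}

\section{Models of Finite Entropy Have Defect Zero.}\label{sec:extract}

\subsection{Small scales.}
A unitary of finite relative entropy looks, at small scales, like the endpoint of a Brownian motion.

\begin{lem}\label{lem:resample}
Let $u=u^N$ be random unitaries and $\F=\F^N$ be $\sigma$-algebras with $\lim D(u\,\|\,\Haar\mid\F)<\infty$. Let $W$ be a unitary Brownian motion independent of $(u,\F)$, and let $0<\eta<1$. For all sufficiently small $\delta>0$ the following holds with $V=W_{\eta\delta+\delta}u$. There is a Hermitian Brownian motion $\widetilde H$, independent of $(V,\F)$, such that the unitary Brownian motion $\widetilde W$ it drives satisfies
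\[
\lim\|u-\widetilde W_\delta V\|_2\leq3\sqrt{\eta\delta}.
\]
\end{lem}

\begin{proof}
The function $\phi(s)=\lim D(W_su\,\|\,\Haar\mid\F)$ is bounded and non-increasing. So $\phi(\eta\delta)-\phi(\eta\delta+\delta)<\eta$ for small $\delta$.

Let $H$ drive $W$. Let $\beta$ be the path of increments of $H$ on $[\eta\delta,\eta\delta+\delta]$, and let $b$ be its total increment. Put $u'=W_{\eta\delta}u$. Then $V=Tu'$, where the unitary $T$ is a function of $\beta$, and $\beta$ is independent of $(u',\F)$. By invariance of Haar measure,
\[
I(b;V,\F)\leq I(\beta;V\mid\F)=D(u'\,\|\,\Haar\mid\F)-D(V\,\|\,\Haar\mid\F).
\]
The right side has limit less than $\eta$. The left side is $D(b/\sqrt\delta\,\|\,\gamma\mid V,\F)$. By (E1) there is a $b'$ with the law of $b$, independent of $(V,\F)$, such that $\lim\|b-b'\|_2\leq\sqrt{2\eta\delta}$.

Adding an independent Brownian bridge, we obtain a Hermitian Brownian motion $\widetilde H$ independent of $(V,\F)$ with $\widetilde H_\delta=-b'$. By \eqref{eq:ubm}, $u'=T^*V$ is within $2\delta$ of $(1-ib)V$, and $\widetilde W_\delta V$ is within $2\delta$ of $(1-ib')V$. Also $\|u-u'\|_2\leq\sqrt{\eta\delta}$. The total error is at most $(1+\sqrt2)\sqrt{\eta\delta}+4\delta$, which is less than $3\sqrt{\eta\delta}$ for small $\delta$.
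\end{proof}

\subsection{Two lemmas on words.}
Given unitaries $c_1,\dots,c_J$, we consider words
\begin{equation}\label{eq:word}
z(U)=g_1(U)\cdots g_\ell(U),\qquad g_j(U)=c_{i_j}U^{\epsilon_j}c_{i_j'}^*,\qquad\epsilon_j=\pm1.
\end{equation}
The first lemma is the Markov type argument of \cite{Ba}.

\begin{lem}\label{lem:markov}
For unitary matrices $U,U'$, the average of $|z(U)-z(U')|^2$ over all choices of the $i_j,i_j',\epsilon_j$ is at most $\ell\,|U-U'|^2$.
\end{lem}

\begin{proof}
Let $P(X)$ be the average of $g(U)Xg(U')^*$ over all letters $g$. The set of letters is closed under inversion, so $P$ is a self-adjoint contraction of $(M_N,|\cdot|)$. The average in the statement is $2\langle(1-P^\ell)1,1\rangle$. For $\ell=1$ it equals $|U-U'|^2$. Finally, $1-\lambda^\ell\leq\ell(1-\lambda)$ on $[-1,1]$.
\end{proof}

We rewrite \eqref{eq:word} as $z=a_0U^{\epsilon_1}a_1\cdots U^{\epsilon_\ell}a_\ell$. For $1\leq j\leq\ell$, put
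\[
p_j=a_0U^{\epsilon_1}a_1\cdots U^{\epsilon_{j-1}}a_{j-1}U^{(\epsilon_j-1)/2},\qquad q_j=p_j^*z.
\]
Thus $z=p_jq_j$. The word $p_j$ contains $a_0,\dots,a_{j-1}$, and $q_j$ contains $a_j,\dots,a_\ell$, each exactly once.

\begin{lem}\label{lem:free}
In a tracial von Neumann algebra, let $U$ be a unitary and $f$ a projection of trace $1/m$. Let $a_0,\dots,a_\ell$ be Haar unitaries, free from each other and from $W^*(f,U)$.
\begin{enumerate}
\item $\tau(p_j^*p_l)=0$ for $j\neq l$.
\item The elements $fp_jp_l^*f$, $j\neq l$, are pairwise orthogonal. So are the elements $fp_jq_lf$, $j\neq l$.
\item Each element $x$ in (2) satisfies $\tau(x^*x)=1/m^2$, and so does $x=fzf$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplying $a_i$ by a scalar $\lambda$ of modulus one preserves the joint law. It multiplies $p_jp_l^*$ by $\lambda^{n_i}$ and $p_jq_l$ by $\lambda^{1+n_i}$, where $n_i=1_{i<j}-1_{i<l}$. For $j\neq l$, the sequence $(n_i)$ is nonzero and determines $(j,l)$. This gives (1) and (2).

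For (3), put $F=a_0^*fa_0$. This projection is free from the algebra generated by $f,U,a_1,\dots,a_\ell$. We have $p_jp_l^*=a_0ya_0^*$ with $y$ a unitary in that algebra, and $\tau(y)=0$ by (1). So $\tau(x^*x)=\tau(FyFy^*)=1/m^2$. Similarly $p_jq_l=a_0y$ with $y$ a unitary in that algebra, and then $\tau(x^*x)=\tau(Fyfy^*)=1/m^2$. The case $j=l$ of the last computation gives $x=fzf$.
\end{proof}

\subsection{Extracting a Gaussian matrix.}

\begin{prop}\label{prop:three}
If a triple $(x_1,x_2,x_3)$ has finite entropy in a model of $M$, then the model has defect zero.
\end{prop}

\begin{proof}
Fix $m\geq2$. By Lemma \ref{lem:corner}, it suffices to find a corner model with defect at most $8/\sqrt m$.

\smallskip\noindent\emph{Step 1: a unitary of finite conditional entropy.}
Let $u=(x_1+i)(x_1-i)^{-1}$. Under this Cayley transform, Haar measure corresponds to the measure on $M_N^{sa}$ with density proportional to $\det(1+Y^2)^{-N}$. The density of $\gamma$ with respect to it is
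\[
Z_N^{-1}\exp\big(N^2\tr(\log(1+Y^2)-Y^2/2)\big).
\]
The exponent is at most $N^2$, and it is nonnegative when $\|Y\|\leq1$. So $Z_N$ is at least the Haar measure of a fixed operator norm ball, which is at least $e^{-\kappa N^2}$. Hence the density is at most $e^{O(N^2)}$. Writing $\F_0=\sigma(x_2^N,x_3^N)$, we obtain
\[
\lim D(u^N\,\|\,\Haar\mid\F_0)<\infty.
\]

By Lemma \ref{lem:volume}, $M_0=W^*(x_2,x_3)$ is a II$_1$ factor. Its elements have $\F_0$-measurable representatives. Choose a unital copy of $M_m$ in $M_0$, with minimal projection $f$. After an $\F_0$-measurable conjugation, this copy is represented by $M_m\otimes1$. The last display is unaffected. The corner model of $fMf$ lives on $E=fM_Nf$. We give $E$ its normalized trace $\tr'=m\tr$ and the corresponding norms $|\cdot|'$ and $\|\cdot\|_2'$.

Let $\xi$ be a record, and put $\F=\sigma(\F_0,\xi)$. Conditioning on $\xi$ increases $D$ by at most a constant, so Lemma \ref{lem:resample} applies to $(u^N,\F)$. Choose $L\geq1$, and then $\eta$, so that
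\begin{equation}\label{eq:constants}
e^{-L/2}(\sqrt m+1)\leq\frac1{\sqrt m},\qquad m\sqrt{18\eta(L+1)}\leq\frac1{\sqrt m}.
\end{equation}
Take $\delta\leq1$, $V$, $\widetilde H$ and $\widetilde W$ from Lemma \ref{lem:resample}. Put
\[
U_s=\widetilde W_sV\quad(0\leq s\leq\delta),\qquad\ell=\lceil L/\delta\rceil.
\]
Then $L\leq\ell\delta\leq L+1$.

\smallskip\noindent\emph{Step 2: the evolution of a word.}
Let $c_1,\dots,c_J$ be unitaries in $M_0$, to be chosen later, with $\F_0$-measurable representatives. Let $z$ be a word \eqref{eq:word}. It\^o's formula gives
\[
dz(U_s)=i\sum_j\epsilon_jp_j\,d\widetilde H\,q_j-\frac\ell2z(U_s)\,ds-\sum_{j<l}\epsilon_j\epsilon_l\tr(p_j^*p_l)\,p_jq_l\,ds,
\]
with $p_j,q_j$ evaluated at $U_s$. Hence $Z_s=\sqrt m\,fz(U_s)f\in E$ satisfies
\[
dZ_s=\Sigma_s(d\widetilde H)-\frac\ell2Z_s\,ds+R_s\,ds,
\]
where
\[
\Sigma_s(X)=i\sqrt m\sum_j\epsilon_jfp_jXq_jf,\qquad|R_s|'\leq\sqrt m\sum_{j<l}|\tr(p_j^*p_l)|.
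\]

Regard $\Sigma_s$ as a real-linear map from $(M_N^{sa},|\cdot|)$ to $(E,|\cdot|')$. Its adjoint is
\[
\Sigma_s^*(Y)=\tfrac12m^{3/2}\sum_l\epsilon_l\,(iq_lY^*p_l-ip_l^*Yq_l^*).
\]
So the positive operator $K_s=2m^{-2}\Sigma_s\Sigma_s^*$ on $E$ is
\begin{equation}\label{eq:K}
K_s(Y)=\sum_{j,l}\epsilon_j\epsilon_l\,f\big(p_jp_l^*\,Y\,q_l^*q_j-p_jq_l\,Y^*\,p_lq_j\big)f.
\end{equation}
The real dimension of $E$ is $2N^2/m^2\leq N^2$. We can therefore write $\Sigma_s=(m/\sqrt2)K_s^{1/2}O_s$ with $O_s$ adapted and $O_sO_s^*=1$. By L\'evy's theorem, $dC=(m/\sqrt2)O_s\,d\widetilde H$ defines a Brownian motion in $E$ independent of $(V,\F)$. Its covariance per unit time is $(\dim E)^{-1}$ times the identity, which is that of a Ginibre matrix. Thus
\begin{equation}\label{eq:sde}
dZ_s=K_s^{1/2}\,dC_s-\frac\ell2Z_s\,ds+R_s\,ds.
\end{equation}

For a real-linear operator $T$ on $E$, put $\|T\|_\HS^2=\operatorname{Tr}(T^*T)/\dim E$. Suppose that $T(Y)=\sum A_\alpha YB_\alpha$ or $T(Y)=\sum A_\alpha Y^*B_\alpha$, where $A_\alpha,B_\alpha\in E$ and the $B_\alpha$ are contractions. Then
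\[
\|T\|_\HS^2=\sum_{\alpha,\beta}\tr'(A_\beta^*A_\alpha)\tr'(B_\alpha B_\beta^*)\leq\sum_{\alpha,\beta}|\tr'(A_\beta^*A_\alpha)|.
\]
In \eqref{eq:K}, the terms with $j=l$ which are linear in $Y$ add up to $\ell Y$. Separating the remaining terms into three groups, we get
\begin{multline}\label{eq:Kbound}
\|K_s-\ell\|_\HS\leq\Big(\sum_{\alpha,\beta}|\tr'(A_\beta^*A_\alpha)|\Big)^{1/2}\\
+\Big(\sum_{\alpha,\beta}|\tr'(\hat A_\beta^*\hat A_\alpha)|\Big)^{1/2}+\ell\,|fz(U_s)f|'.
\end{multline}
Here $\alpha,\beta$ run over the pairs $(j,l)$ with $j\neq l$, and $A_{(j,l)}=fp_jp_l^*f$, $\hat A_{(j,l)}=fp_jq_lf$.

\smallskip\noindent\emph{Step 3: choice of the word.}
Choose $J$ so large that at least half of the words \eqref{eq:word} have $2\ell$ distinct indices. Call these words \emph{regular}.

Let $\widetilde M$ be the subalgebra of the ultraproduct generated by $M_0$ and the $U_s$. It has separable predual, since $\|U_s-U_{s'}\|_2^2\leq|s-s'|$. Applying (F1) first to $W$ and then to $\widetilde W$, we see that its inclusion in the ultraproduct is a model. Up to conjugation, $(x_2,x_3)$ has finite entropy in this model. So $M_0'\cap\widetilde M=\mathbb C$ by Lemma \ref{lem:volume}.

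If the $c_i$ were Haar unitaries free from each other and from $\widetilde M$, then so would be $a_0,\dots,a_\ell$ for every regular word. By Lemma \ref{lem:free}, our bound for $|R_s|'$ would then vanish. Each of the three terms in \eqref{eq:Kbound} would be at most $\ell/\sqrt m$.

These bounds are continuous functions of finitely many mixed moments of $f$, $U_s$ and the $c_i$. They are equicontinuous in $s$, uniformly in $N$ and in the $c_i$. By (F2) we can therefore choose $c_1,\dots,c_J\in M_0$ such that, for every regular word,
\begin{equation}\label{eq:good}
\lim\sup_s\|R_s\|_2'\leq\frac\ell{\sqrt m},\qquad\lim\sup_s\E\|K_s-\ell\|_\HS^2\leq\frac{16\ell^2}m.
\end{equation}
The suprema are over $0\leq s\leq\delta$.

By Lemmas \ref{lem:resample} and \ref{lem:markov}, the average of $\lim\|z(u^N)-z(U_\delta)\|_2^2$ over all words is at most $9\eta\ell\delta$. Fix a regular word for which this limit is at most $18\eta\ell\delta$. For any matrix $X$ we have $|\sqrt m\,fXf|'\leq m|X|$. So \eqref{eq:constants} gives
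\begin{equation}\label{eq:tilt}
\lim\|\sqrt m\,fz(u^N)f-Z_\delta\|_2'\leq\frac1{\sqrt m}.
\end{equation}

\smallskip\noindent\emph{Step 4: comparison with a Gaussian.}
Extend $C$ independently to negative times, and put
\[
\widehat C=\int_{-\infty}^\delta e^{-\ell(\delta-s)/2}\sqrt\ell\,dC_s.
\]
This is a Ginibre matrix in $E$, independent of $\xi$. Solving \eqref{eq:sde}, we write $Z_\delta-\widehat C$ as a sum of three terms.

The first is $e^{-\ell\delta/2}Z_0$ minus the integral over negative times. It has norm at most $e^{-L/2}(\sqrt m+1)\leq1/\sqrt m$.

The second is $\int_0^\delta e^{-\ell(\delta-s)/2}(K_s^{1/2}-\sqrt\ell)\,dC_s$. We have
\[
\|K_s^{1/2}-\sqrt\ell\|_\HS\leq\ell^{-1/2}\|K_s-\ell\|_\HS.
\]
By It\^o's isometry and \eqref{eq:good}, the limit of the norm of this term is at most $4/\sqrt m$.

The third is $\int_0^\delta e^{-\ell(\delta-s)/2}R_s\,ds$. By \eqref{eq:good}, the limit of its norm is at most $2/\sqrt m$.

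Adding \eqref{eq:tilt}, we find that $\sqrt m\,fz(u)f\in fMf$ is represented by matrices within $8/\sqrt m$ of $\widehat C$. The record $\xi$ was arbitrary, so the corner model has defect at most $8/\sqrt m$.
\end{proof}

\begin{prop}\label{prop:two}
If a pair $(x_1,x_2)$ has finite entropy in a model of $M$, then the model has defect zero.
\end{prop}

\begin{proof}
Let $e_1,e_2,e_3$ be as in Lemma \ref{lem:volume}, represented by spectral projections of $x_2^N$ of rank $N/3$. Put $v_1=e_1$. For $i=2,3$, let $v_i$ be the polar part of $e_ix_1e_1$. By that lemma, $v_i^*v_i=e_1$ and $v_iv_i^*=e_i$. Since $e_ix_1e_1$ has no kernel on $e_1$, the polar part of $e_i^Nx_1^Ne_1^N$ represents $v_i$.

The matrix units $v_iv_j^*$ give a corner model of $e_1Me_1$. Here we identify the range of $e_1^N$ with $\mathbb C^{N/3}$ by a measurable function of $x_2^N$.

If $(x_1^N,x_2^N)$ had law $\gamma^2$, the diagonal blocks of $x_1^N$ would be independent of each other and of the off-diagonal blocks, given $x_2^N$. The three matrices $\sqrt3\,v_i^{N*}x_1^Nv_i^N$ would then be independent GUE matrices of size $N/3$. By data processing, the triple $(\sqrt3\,v_i^*x_1v_i)_{i=1}^3$ has finite entropy in the corner model. Apply Proposition \ref{prop:three} and Lemma \ref{lem:corner}.
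\end{proof}

\section{Infinite Sequences of Finite Entropy.}\label{sec:sequence}

\begin{prop}\label{prop:sequence}
Suppose that a model of $M$ has defect zero. There are self-adjoint $y_1,y_2,\dots\in M$, powers of two $k=k(N)\to\infty$, and random self-adjoint matrices $y_1^N,\dots,y_k^N$ with the following properties.
\begin{enumerate}
\item For each $i$, the matrices $y_i^N$ represent $y_i$, and $\|y_i^N\|\leq7$ with probability tending to one.
\item $D(y_1^N,\dots,y_k^N\,\|\,\gamma^k)\leq1$ for almost all $N$ in the sense of the ultrafilter.
\end{enumerate}
\end{prop}

\begin{proof}
We first note a self-adjoint form of Lemma \ref{lem:tuples}. Given a record $\xi$, an integer $k$ and $\eps>0$, there is a self-adjoint $k$-tuple $z$ in $M$ with $\|z_i\|\leq2$ which is within $\eps$ of a $k$-tuple of independent GUE matrices, independent of $\xi$. Indeed, take $\sqrt2$ times the real parts and truncate the spectrum to $[-2,2]$. Truncation is $1$-Lipschitz for $|\cdot|$, and it moves a GUE matrix by $o(1)$.

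For a self-adjoint $k$-tuple $x$ in $M$, put
\[
D_k(x)=\lim D(x^N+2^{-k}G\,\|\,\gamma^k),
\]
where $G$ is a tuple of independent GUE matrices, independent of the model. By (E3), this does not depend on the representatives. We construct $k$-tuples $x^{(k)}$ with $D_k(x^{(k)})\leq\frac12-2^{-k-1}$, starting from the empty tuple.

Given $x^{(k)}$, let $x=(x^{(k)},0)$. Let $\sigma$ be the diagonal scaling of $(k+1)$-tuples with entries
\[
\sigma_i=(4^{-k}-4^{-k-1})^{1/2}\quad(i\leq k),\qquad\sigma_{k+1}=(1-4^{-k-1})^{1/2}.
\]
Let $G,G'$ be independent GUE tuples, independent of the model. Then $x^N+\sigma G'+2^{-k-1}G$ has the law of $x^{(k),N}+2^{-k}G$ followed by one independent GUE matrix. So its relative entropy has limit $D_k(x^{(k)})$.

Choose a self-adjoint record $\tilde x$ within $\eps$ of $x^N$. Choose a self-adjoint tuple $z$ in $M$, with $\|z_i\|\leq2$, within $\eps$ of a GUE tuple $G''$ independent of $\tilde x$. Put $x^{(k+1)}=x+\sigma z$. Its representative is within $2\eps$ of $\tilde x+\sigma G''$. The latter has the same law as $\tilde x+\sigma G'$, which is within $\eps$ of $x^N+\sigma G'$. Two applications of (E3) show that, for small $\eps$,
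\[
D_{k+1}(x^{(k+1)})\leq D_k(x^{(k)})+2^{-k-2}.
\]
This completes the induction.

We have $\|x_i^{(i)}\|\leq2$ and $\|x_i^{(k+1)}-x_i^{(k)}\|\leq2^{1-k}$ for $k\geq i$. So $x_i^{(k)}$ converges in norm to an element $y_i$, and $\|x_i^{(k)}\|\leq4$ for all $k$. Put $y_i^N=x_i^{(k),N}+2^{-k}G_i$ for $i\leq k$. If $k=k(N)$ tends to infinity slowly enough through powers of two, then (1) and (2) hold.
\end{proof}

\section{Free Brownian Motion inside $M$.}\label{sec:bm}

\subsection{A path with drift of finite energy.}

\begin{prop}\label{prop:path}
Suppose that $M$ has a model of defect zero in which the elements of $Q\subset M$ have non-random representatives. There are self-adjoint elements $Y_s\in M$, indexed by the dyadic $s\in[0,1]$, and a tracial von Neumann algebra $\mathcal N\supset M$ with the following properties. For $s\in[0,1]$, put
\[
P_s=W^*(Q,\ Y_r:r\leq s,\ r\text{ dyadic})\subset M.
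\]
Then for dyadic $s$,
\[
Y_s=S_s+\int_0^sw_r\,dr.
\]
Here $w\in L^2([0,1];L^2(\mathcal N)_{sa})$. For dyadic $s<s'$, the increment $S_{s'}-S_s\in\mathcal N$ is centered semicircular of variance $s'-s$ and is free from $P_s$.
\end{prop}

\begin{proof}
Take $y_i$, $y_i^N$ and $k=k(N)$ from Proposition \ref{prop:sequence}. Let $\psi_1,\psi_2,\dots$ be the Haar orthonormal basis of $L^2[0,1]$ in its usual order. Put
\[
Y_s=\sum_iy_i\int_0^s\psi_i,\qquad Y_s^N=\sum_{i\leq k}y_i^N\int_0^s\psi_i.
\]
For dyadic $s$ the first sum is finite, and $Y_s^N$ represents $Y_s$.

Since $k$ is a power of two, the normalized increments
\[
X_j=\sqrt k\,(Y^N_{j/k}-Y^N_{(j-1)/k}),\qquad1\leq j\leq k,
\]
are obtained from $(y_1^N,\dots,y_k^N)$ by an orthogonal transformation. By the chain rule,
\[
\sum_{j=1}^kD(X_j\,\|\,\gamma\mid X_1,\dots,X_{j-1})\leq1.
\]
Apply (E1) successively, with a new auxiliary variable each time. We obtain GUE matrices $G_j$ such that $G_j$ is independent of $(X_l,G_l)_{l<j}$, and $\sum_j\|X_j-G_j\|_2^2\leq2$.

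Let $\mathcal N$ be the ultraproduct over the enlarged probability spaces. Let $S_s\in\mathcal N$ be represented by $k^{-1/2}\sum_{j\leq ks}G_j$. The matrix representing $S_{s'}-S_s$ is $\sqrt{s'-s}$ times a GUE matrix, and it is independent of $(Y_r^N)_{r\leq s}$. The representatives of $Q$ are non-random. So (F1) gives the assertion about increments.

Put $A_s=Y_s-S_s$. By the Cauchy--Schwarz inequality, for every dyadic partition $(s_i)$ of $[0,1]$,
\[
\sum_i\frac{\|A_{s_i}-A_{s_{i-1}}\|_2^2}{s_i-s_{i-1}}\leq\lim\sum_j\|X_j-G_j\|_2^2\leq2.
\]
Thus the difference quotients of $A$ along the dyadic partitions form a bounded martingale in $L^2([0,1];L^2(\mathcal N))$. Its limit $w$ satisfies $A_s=\int_0^sw_r\,dr$.
\end{proof}

\subsection{The innovation process.}
With the notation of Proposition \ref{prop:path}, let $v_r=E_{P_r}(w_r)$. This is a measurable function of $r$, because the projections $E_{P_r}$ increase with $r$. For dyadic $s$, define
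\[
B_s=Y_s-\int_0^sv_r\,dr\ \in L^2(P_s)\subset L^2(M).
\]

\begin{prop}\label{prop:innovation}
For dyadic $s<s'$, the element $B_{s'}-B_s$ is centered semicircular of variance $s'-s$ and is free from $P_s$. In particular it is bounded and belongs to $P_{s'}$.
\end{prop}

\begin{proof}
We use Lindeberg's method. Let $S'$ be a standard semicircular element free from $\mathcal N$. For self-adjoint $x\in L^2$, regarded as an affiliated operator, put
\[
\Phi(x)=\tau\big(b_1(x-\zeta_1)^{-1}\cdots b_d(x-\zeta_d)^{-1}\big),
\]
where $b_1,\dots,b_d\in P_s$ and $\zeta_1,\dots,\zeta_d\in\mathbb C\setminus\mathbb R$ are fixed. These numbers determine the joint law of $x$ and $P_s$. So it suffices to prove that
\begin{equation}\label{eq:goal}
\Phi(B_{s'}-B_s)=\Phi(\sqrt{s'-s}\,S').
\end{equation}

By the resolvent identity, for self-adjoint $x,e\in L^2$,
\begin{equation}\label{eq:taylor}
|\Phi(x+e)-\Phi(x)-\tau(g(x)e)|\leq\kappa\|e\|_2^2.
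\end{equation}
Here $g(x)$ is a fixed finite sum of products of the $b_j$ and the resolvents of $x$. It is bounded, and $\|g(x+x')-g(x)\|\leq\kappa\|x'\|$ for bounded self-adjoint $x'$. The constant depends only on the $b_j$ and $\zeta_j$.

Divide $[s,s']$ by dyadic points $s=s_0<\dots<s_n=s'$ with equal spacing $t$. Write
\[
B_{s_i}-B_{s_{i-1}}=\Delta_i+e_i,\qquad\Delta_i=S_{s_i}-S_{s_{i-1}},\qquad e_i=\int_{s_{i-1}}^{s_i}(w_r-v_r)\,dr.
\]
Then
\[
\|\Delta_i\|=2\sqrt t,\qquad E_{P_{s_{i-1}}}(e_i)=0,\qquad\sum_i\|e_i\|_2^2\leq t\,\|w\|^2,
\]
where $\|w\|$ is the norm in $L^2([0,1];L^2(\mathcal N))$.

Put $\Phi_i=\Phi(B_{s_i}-B_s+\sqrt{s'-s_i}\,S')$. The two sides of \eqref{eq:goal} are $\Phi_n$ and $\Phi_0$. Fix $i$, and let
\[
x=B_{s_{i-1}}-B_s+\sqrt{s'-s_i}\,S'.
\]
Then $\Phi_i=\Phi(x+\Delta_i+e_i)$. The element $\Delta_i+\sqrt{s'-s_i}\,S'$ is semicircular of variance $s'-s_{i-1}$ and is free from $P_{s_{i-1}}$. Therefore $\Phi_{i-1}=\Phi(x+\Delta_i)$.

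The element $g(x)$ lies in $W^*(P_{s_{i-1}},S')$. Since $S'$ is free from $\mathcal N$, the conditional expectation of $g(x)$ onto $\mathcal N$ lies in $P_{s_{i-1}}$. Hence $\tau(g(x)e_i)=0$. Applying \eqref{eq:taylor} at $x+\Delta_i$, we get
\[
|\Phi_i-\Phi_{i-1}|\leq2\kappa\sqrt t\,\|e_i\|_2+\kappa\|e_i\|_2^2.
\]
Sum over $i$ and use $nt\leq1$. This gives
\[
|\Phi_n-\Phi_0|\leq2\kappa\sqrt t\,\|w\|+\kappa t\,\|w\|^2.
\]
Letting $t\to0$ proves \eqref{eq:goal}.
\end{proof}

\section{Free Group Subfactors and Free Entropy Dimension.}

\begin{proof}[Proof of Theorem A]
Take the model of Lemma \ref{lem:model}. It has defect zero by Proposition \ref{prop:two}. By Lemma \ref{lem:corner}, so does the conjugate model in which $Q$ is non-random. Propositions \ref{prop:path} and \ref{prop:innovation} therefore apply. Put $s_j=1-2^{-j}$. The elements
\[
2^{j/2}(B_{s_j}-B_{s_{j-1}}),\qquad j\geq1,
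\]
are standard semicircular elements of $M$. The $j$-th one is free from $P_{s_{j-1}}$, which contains $Q$ and all the preceding ones. So they form a free family which is free from $Q$, and they generate a copy of $L(\mathbb F_\infty)$.
\end{proof}

\begin{proof}[Proof of Corollaries 1 and 2]
Let $M=W^*(x_1,\dots,x_n)$ with $\chi(x_1,\dots,x_n)>-\infty$. Projecting a set of microstates onto its first two coordinates does not decrease its Gaussian measure. So $\chi(x_1,x_2:M)>-\infty$. Theorem A with $Q=\mathbb C$ gives Corollary 1.

If $M=L(\mathbb F_n)$ with $2\leq n\leq\infty$, let $x_1,x_2$ be two members of a free semicircular generating family. Then $\chi(x_1,x_2:M)>-\infty$ by (F1). Theorem A applies to every amenable $Q$, and $L(\mathbb F_\infty)$ contains a Haar unitary.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{lem:model} with $Q=\mathbb C$ and Proposition \ref{prop:two}, $M$ has a model of defect zero. Take the sequence $(y_i)$ of Proposition \ref{prop:sequence}, and fix $n$. We have $D(y_1^N,\dots,y_n^N\,\|\,\gamma^n)\leq1$.

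Fix a finite tuple $x'$ in $M$ and a precision. With probability tending to one, $(y_1^N,\dots,y_n^N)$ is a microstate for $(y_1,\dots,y_n)$ in the presence of $x'$, with norms at most $7$. By (E2), the set of these microstates has Gaussian measure at least $e^{-(1+o(1))N^2}$. Hence $\chi(y_1,\dots,y_n:M)>-\infty$.

Now suppose that $x'$ generates $M$. The microstates of the generating tuple $(y_1,\dots,y_n,x')$ project onto the set just considered. A ball of radius $\eps$ in $(M_N^{sa})^n$ has Gaussian measure at most $(\kappa\eps)^{nN^2}$. So covering these microstates requires at least $e^{-(1+o(1))N^2}(\kappa\eps)^{-nN^2}$ such balls. Jung's covering formula for $\delta_0$ \cite{Ju03} gives $\delta_0(y_1,\dots,y_n,x')\geq n$.
\end{proof}

\subsection{Examples.}
Let $n\geq2$. The following factors are generated by $n$-tuples of finite free entropy. Each of them therefore contains $L(\mathbb F_\infty)$, free from any prescribed amenable subalgebra, and has generating sets of arbitrarily large free entropy dimension.

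\begin{enumerate}
\item The factor $W^*(x_1+ts_1,\dots,x_n+ts_n)$. Here $x$ is any self-adjoint tuple which has microstates, $s$ is a free semicircular family free from $x$, and $t>0$ is arbitrarily small. The entropy is finite because one can add $t$ times a GUE tuple to a fixed microstate of $x$.
\item The factor generated by any maximizer of $\chi(x)-\tau(V(x))$ among self-adjoint tuples with $\|x_i\|\leq R$. Here $R>0$ and $V$ is an arbitrary self-adjoint polynomial. These are the equilibrium laws of \cite{Hi}. In contrast with \cite{GS}, the potential $V$ need not be convex or close to quadratic.
\end{enumerate}

\end{document}
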